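# A uniform bound for orthogonal exponentials on the ball, and polylogarithmic Manin–Mumford for Bessel zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa\ge0$, $\kappa\ne1/2$. Binyamini, Kiro, Kozma and Pila showed that an algebraic variety contains $O(H^\epsilon)$ maximal special subvarieties of height at most $H$ attached to the zeros of $J_\kappa$. We show that the special points with all coordinates of size between $T$ and $T^K$ lie on $K^{O(1)}$ special subvarieties of the variety, uniformly in $T$. This gives a polylogarithmic bound for every $\kappa$, and the bound $O(\log\log H)$ for curves. We then prove that the number of mutually orthogonal exponentials on the ball in $\mathbb R^m$, $m\ge2$, is bounded in terms of $m$ alone.

## 1. Introduction

Fix a real $\kappa\ge0$, $\kappa\ne1/2$, and let $\mathcal Z$ be the set of positive zeros of $J_\kappa$. The nonzero complex zeros form the set $\pm\mathcal Z$, and $\min\mathcal Z>2$. All constants may depend on $\kappa$.

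Following [BKKP], a *special subvariety* of $(\mathbb C^\times)^n$ is a nonempty subvariety defined by equations of the forms $x_i=\beta$ with $\beta\in\pm\mathcal Z$, and $x_j=\pm x_k$ with $j\neq k$. Its *height* is the maximum of $1$ and the absolute values of its constant coordinates. *Special points* are the special subvarieties of dimension zero.

A *Bessel distance set* is a subset of $\mathbb R^m$ whose nonzero distances all lie in $\mathcal Z$. The exponentials $e^{2\pi i\lambda\cdot u}$, $\lambda\in\Lambda$, are mutually orthogonal on the unit ball of $\mathbb R^m$ exactly when $2\pi\Lambda$ is a Bessel distance set for $\kappa=m/2$.

### Previous results

The best bounds known to me are those of Binyamini, Kiro, Kozma and Pila [BKKP, Theorems 1.2, 1.5 and 7.1]:

* A variety $V\subset(\mathbb C^\times)^n$ contains $O_{V,\epsilon}(H^\epsilon)$ maximal special subvarieties of height at most $H$.
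* A Bessel distance set has $O_{m,\epsilon}(R^\epsilon)$ points in $[-R,R]^m$.

When $\kappa\in\mathbb Z+\frac12$, so that $J_\kappa$ is elementary, they obtain polylogarithmic bounds in both statements.

For the disk, the earlier bounds were $O(R)$ by Iosevich–Jaming [IJ], $O(R^{2/3})$ by Iosevich–Kolountzakis [IK], and $O(R^{3/5+\epsilon})$ by Zakharov [Z]. Fuglede [F] and Iosevich–Rudnev [IR] proved that every orthogonal set for the ball is finite. Whether the sizes of these sets are uniformly bounded has been open, even for the disk; see [IK], [K, §5] and [BKKP, §1].

### New results

**Theorem 1.** *For $n,d\ge1$ there is $c=c(\kappa,n,d)$ with the following property. Let $V\subset(\mathbb C^\times)^n$ be defined by complex polynomials of degree at most $d$, and let $T,K\ge2$. Then the special points of $V$ with*
$$T\le|x_j|\le T^K\qquad(1\le j\le n)$$
*are covered by at most $K^c$ special subvarieties contained in $V$.*

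**Corollary 2.** *Let $V$ be as above and let $H\ge3$.*

(a) *$V$ contains $O_{n,d}((\log H)^c)$ maximal special subvarieties of height at most $H$.*

(b) *Let $0<\delta\le1$. Outside its positive-dimensional special subvarieties, $V$ has $O_{n,d,\delta}(\log\log H)$ special points of height at most $H$ with $\min_j|x_j|\ge\max_j|x_j|^\delta$.*

(c) *If $V$ is an irreducible curve that is not special, it has $O_V(\log\log H)$ special points of height at most $H$.*

**Theorem 3.** *There is a constant $N(\kappa,m)$ such that every Bessel distance set in $\mathbb R^m$ has at most $N(\kappa,m)$ points. In particular, for $m\ge2$, the number of mutually orthogonal exponentials on the unit ball of $\mathbb R^m$ is bounded in terms of $m$ alone.*

Both theorems fail for $\kappa=1/2$. The constants are not made explicit. I do not prove finiteness in Corollary 2, nor Fuglede's conjectured bound $m+1$.

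### Method and credits

As in [BKKP], zeros are labelled by integers and the counting is combined with functional transcendence. No o-minimality is used here.

Proposition 5(b) is a differential-field version of [BKKP, Lemmas 5.1 and 5.2]. We need it for all solutions of the differential system, so we give a proof. The elementary case begins as in [BKKP]. The generic case uses invariant forms as in [A, BCFN] and a reduction to pairs as in [Kc].

The use of Siegel's lemma in point counting is due to Wilkie and Habegger (see the account in [B]). Our auxiliary function is of Waldschmidt's type. The idea of passing to another leaf of a foliation by effective elimination comes from Binyamini [B]. Bounds of the shape $\log\log H$ for integer points on curves go back to Wilkie [W].

## 2. The phase function

Put $\mu=\kappa^2-\frac14\ne0$ and $q(x)=1-\mu/x^2$. The function $y=i\sqrt{\pi x/2}\,H^{(1)}_\kappa(x)$ solves $y''+qy=0$. For $x>0$ it is nonzero and has imaginary part $\sqrt{\pi x/2}\,J_\kappa(x)$. Let $\theta$ be a continuous argument of $y$, and write $y'/y=a+ib$. Then $\mathcal Z=\{x>0:\theta(x)\in\pi\mathbb Z\}$, and
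$$\theta'=b,\qquad b'=-2ab,\qquad a'=b^2-a^2-q(x).\tag{1}$$

Hankel's formulas [Wa, §§7.2–7.3] give $y=\mathrm{const}\cdot e^{ix}h(x)$, where
$$h(x)=\frac1{\Gamma(\kappa+\frac12)}\int_0^\infty e^{-u}u^{\kappa-1/2}\Big(1+\frac{iu}{2x}\Big)^{\kappa-1/2}du\sim\sum_{k\ge0}\alpha_k\Big(\frac ix\Big)^k$$
uniformly in $|\arg x|\le\pi/4$. Here
$$\alpha_k=2^{-k}\binom{\kappa-1/2}{k}\frac{\Gamma(\kappa+\frac12+k)}{\Gamma(\kappa+\frac12)}.$$
So $\alpha_0=1$, $\alpha_1=\mu/2$, and $|\alpha_k|\le(Ck)^k$ for $k\ge1$. For large $x$,
$$\theta(x)=x+\theta_0+\frac1{2i}\Big(\log h(x)-\log\overline{h(\bar x)}\Big)$$
with $\theta_0$ constant. Cauchy's estimates give
$$\theta'(x)=1-\frac{\mu}{2x^2}+O(x^{-4}),\qquad\theta^{(k)}(x)=O_k(x^{-k-1})\quad(k\ge2).\tag{2}$$
By (1) and (2), $b>0$. The set $\mathcal Z$ is uniformly separated and has $\asymp X$ elements up to $X$, for large $X$.

If $\kappa=\ell+\frac12$ with $\ell\ge1$ an integer, then $\mu=\ell(\ell+1)$ and $h\in\mathbb Q(i)[1/x]$. In this case $\rho_\ell(x)=h(x)/h(-x)$ is a nonconstant rational function, and $b$ equals
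$$b_\ell:=1+\frac{\rho_\ell'}{2i\rho_\ell}\in\mathbb Q(x).$$

**Lemma 4.** *For all large $T$ there are holomorphic functions $\tilde\theta,\tilde a,\tilde b$ on $\{|x|>T^{1/2}\}$ with $|\tilde\theta/\pi|,|\tilde a|,|\tilde b|\le|x|$ and the following property. For real $x\ge T$, the differences $\theta-\tilde\theta$, $a-\tilde a$, $b-\tilde b$ and their first derivatives have absolute value at most $\exp(-T^{1/4})$.*

*Proof.* Let $M=\lfloor T^{1/4}\rfloor$ and $h_M=\sum_{k<M}\alpha_k(i/x)^k$. On $|x|\ge T^{1/2}/2$ we have $h_M=1+O(T^{-1/4})$. Define
$$\tilde\theta=x+\theta_0+\frac{\log h_M(x)-\log h_M(-x)}{2i},\qquad\tilde b=\tilde\theta',\qquad\tilde a=-\frac{\tilde b'}{2\tilde b}.$$
By Cauchy's estimates, the first four derivatives of $\tilde\theta-x$ are $o(1)$ on $|x|>T^{1/2}$. This gives holomorphy and the upper bounds.

For real $x\ge T$, Taylor's formula under the integral gives $|h-h_M|\le|\alpha_M|x^{-M}\le T^{-M/2}$. Hence $\theta-\tilde\theta=O(T^{-M/2})$ on $[T,\infty)$. Its fourth derivative is bounded there. By the Landau–Kolmogorov inequality, its first three derivatives are $O(T^{-M/8})$, which suffices. ∎

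## 3. Functional transcendence

In this section $(F,\partial)$ is any differential field of characteristic zero, with field of constants $C$, and $\mu$ is any nonzero element of $C$. We keep $q(x)=1-\mu/x^2$ and write td for transcendence degree over $C$.

Call $\mu$ *elementary* if $\mu=\ell(\ell+1)$ for an integer $\ell\ge1$, and *generic* otherwise. A *phase* is a tuple $(x,\theta,a,b)\in F^4$ with $\partial x\ne0$ and $b\ne0$ that satisfies (1), where $f'$ means $(\partial x)^{-1}\partial f$. If $\mu$ is elementary we also require $b=b_\ell(x)$.

**Proposition 5.**

(a) *In any phase, $x$ and $\theta$ are algebraically independent over $C$.*

(b) *Let $(x_j,\theta_j,a_j,b_j)$, $1\le j\le n$, be phases with $\operatorname{td}C(\theta_1,\dots,\theta_n)=1$ and $x_j\ne\pm x_k$ for $j\ne k$. Then $x_1,\dots,x_n$ are algebraically independent over $C$.*

We use three classical facts.

* **Ax's theorem** [A, Theorem 3]. Suppose $\partial e_j=e_j\partial\lambda_j$ and $e_j\ne0$ for $1\le j\le n$, with the $\lambda_j$ linearly independent over $\mathbb Q$ modulo $C$. Then $\operatorname{td}C(\lambda,e)\ge n+1$.
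* **Liouville's theorem.** For generic $\mu$, the equation $u'+u^2+q=0$ has no solution algebraic over $C(x)$. Over $\mathbb C$ this holds because the Galois group of Bessel's equation is $\mathrm{SL}_2$ [Kc]. The general case follows by embedding a finitely generated field of definition in $\mathbb C$.
* **The Goursat–Kolchin–Ribet lemma.** Let $C$ be algebraically closed. If a proper subalgebra of $\mathfrak{sl}_2(C)^n$ surjects onto each factor, then its image in some pair of factors is the graph of conjugation by an element of $\mathrm{SL}_2(C)$.

Write $\{y,x\}$ for the Schwarzian derivative.

**Lemma 6.** *If a nonconstant algebraic function $y(x)$ satisfies*
$$\{y,x\}+2q(y)y'^2=2q(x),\tag{3}$$
*then $y=\pm x$.*

*Proof.* We may take $C=\mathbb C$ and regard $x,y$ as functions on a compact Riemann surface. Choose $\kappa_0$ with $\kappa_0^2=\mu+\frac14$ and $\operatorname{Re}\kappa_0\ge0$. In a local parameter $s$ at a point $p$, equation (3) reads
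$$\{x,s\}+2q(x)\dot x^2=\{y,s\}+2q(y)\dot y^2.$$
If $x$ has a pole at $p$, the left side is $2\dot x^2+O(s^{-2})$ and has a pole of order at least four. Otherwise it is $(1-\delta_x^2)/(2s^2)+O(s^{-1})$, where
$$\delta_x=1+\operatorname{ord}_p(dx)+(2\kappa_0-1)\operatorname{ord}_p(x).$$
If $e$ is the ramification index of $x$ at $p$, then $\delta_x=e$ when $x(p)\ne0$, and $\delta_x=2\kappa_0e$ when $x(p)=0$.

So $x$ and $y$ have the same poles, and there $y/x$ and $y'$ take the values $\pm1$. At all other points $\delta_x=\pm\delta_y$, which forces $\delta_x=\delta_y$ because $\operatorname{Re}\kappa_0\ge0$. Therefore
$$\operatorname{div}(y')=(1-2\kappa_0)\operatorname{div}(y/x).$$

If $y/x$ is constant, it is $\pm1$. Suppose it is not constant. Then $\kappa_0$ is rational, and $y'^N=\mathrm{const}\cdot(y/x)^{N(1-2\kappa_0)}$ for some integer $N\ge1$. Replacing $y$ by $-y$ if necessary, take a Puiseux expansion at infinity
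$$y=x+\gamma x^\sigma+\cdots,\qquad\gamma\ne0,\quad\sigma<1.$$
The last identity gives $\sigma=1-2\kappa_0$, which is nonzero since $\mu\ne0$. Thus $y'^2-1\sim2\gamma\sigma x^{\sigma-1}$. But $\{y,x\}$ and $q(y)-q(x)$ are both $O(x^{\sigma-3})$. This contradicts (3). ∎

*Proof of Proposition 5.* Passing to the algebraic closure of $F$, we may assume that $C$ is algebraically closed. In the elementary case, Ax's theorem applies to $e=\rho_\ell(x)$ and $\lambda=2i(\theta-x)$, and this proves (a). In the generic case, if $\theta$ were algebraic over $C(x)$, then $a+ib$ would be too, contrary to Liouville's theorem.

For (b), suppose that $x_1,\dots,x_n$ is a minimal algebraically dependent set, so $n\ge2$. We use the Kähler differentials $\Omega_{F/C}$. Elements are algebraically independent over $C$ exactly when their differentials are $F$-linearly independent.

**Elementary case.** We have $\operatorname{td}C(x,\theta)\le n$. The elements $\rho_\ell(x_j)$, $j<n$, are algebraically independent. So Ax's theorem applies to these indices and gives $\operatorname{td}C(x,\theta)=n$. Hence the span of the $dx_j$ meets the span of the $d\theta_j$ only in zero.

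Ax's theorem for all $n$ indices gives integers $c_j$, not all zero, with $\sum c_j(\theta_j-x_j)\in C$. Then also $\prod\rho_\ell(x_j)^{c_j}\in C$. It follows that
$$\sum c_j\,dx_j=0,\qquad\sum c_j(b_\ell(x_j)-1)\,dx_j=0.$$
By minimality, the linear relation among the $dx_j$ is unique up to scaling and involves every index. So $b_\ell(x_1)=b_\ell(x_2)$. Hence $n=2$ and $x_2=\alpha x_1+\gamma$ with $\alpha,\gamma\in C$, $\alpha\neq0$. Comparing the terms in $x_1^{-2}$ and $x_1^{-3}$ by means of (2) gives $\alpha^2=1$ and $\gamma=0$, a contradiction.

**Generic case.** After a Picard–Vessiot extension, which does not change $C$, choose $y_j^\pm\ne0$ with $\partial y_j^\pm=(a_j\pm ib_j)y_j^\pm\partial x_j$. Scale them so that
$$Y_j=\begin{pmatrix}y_j^+&y_j^-\\(a_j+ib_j)y_j^+&(a_j-ib_j)y_j^-\end{pmatrix}$$
has determinant one. This is possible because
$$\partial Y_j=A(x_j)Y_j\,\partial x_j,\qquad A(x)=\begin{pmatrix}0&1\\-q(x)&0\end{pmatrix}.$$
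Put
$$\tau_j=y_j^+/y_j^-,\qquad\eta_j=\frac{d\tau_j}{\tau_j}-2i\,d\theta_j,\qquad\omega_j=Y_j^{-1}\big(dY_j-A(x_j)Y_j\,dx_j\big).$$
Let $r$ be the dimension of the $C$-span of the $\eta_j$. By Ax's theorem, $r\ge1$. Let $E=C(x,\theta,Y)$, with all indices included. Since $\operatorname{td}C(\theta)=1$,
$$\operatorname{td}C(\theta,\tau)\le r+1,\qquad\operatorname{td}E\le(r+1)+2n+(n-1)=r+3n.\tag{4}$$

*Step 1: a Lie algebra.* Let $\mathfrak g=C^r\oplus\mathfrak{sl}_2(C)^n$, with $C^r$ abelian. Let $\omega$ be the $\mathfrak g$-valued form consisting of a basis of the span of the $\eta_j$, followed by $\omega_1,\dots,\omega_n$. Direct calculation gives
$$\iota_\partial\omega=0,\qquad d\omega=-\tfrac12[\omega,\omega].\tag{5}$$
Write $\omega=\sum h_s\otimes\alpha_s$, with $h_s\in\mathfrak g$ and with as few terms as possible. Let $\mathfrak h$ be the span of the $h_s$.

The $\alpha_s$ are $C$-linearly independent $C$-combinations of the entries of $\omega$. By (5), they are killed by the Lie derivative $\iota_\partial d+d\iota_\partial$. Applying this operator to a shortest $F$-linear relation, with one coefficient normalised to $1$, shows that they are $F$-linearly independent.

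The forms $\alpha_s\wedge\alpha_t$, $s<t$, are therefore independent, and (5) shows that $\mathfrak h$ is a Lie subalgebra. The $\alpha_s$ lie in the span of $dE$ and in the kernel of $\iota_\partial$. Hence
$$\dim\mathfrak h\le\operatorname{td}E-1<\dim\mathfrak g.\tag{6}$$

*Step 2: reduction to two phases.* By construction, $\mathfrak h$ surjects onto $C^r$. It also surjects onto each $\mathfrak{sl}_2$. Otherwise its image in the $j$th factor is solvable and has a common eigenvector $v\in C^2$. Write $Y_jv=(f_1,f_2)^t$; here $f_1\ne0$ because $\tau_j\notin C$. Then $u=f_2/f_1$ satisfies $du=-(u^2+q(x_j))dx_j$, contrary to Liouville's theorem.

The image of $\mathfrak h$ in $\mathfrak{sl}_2^n$ is proper, for otherwise $[\mathfrak h,\mathfrak h]=\mathfrak{sl}_2^n$ and $\mathfrak h=\mathfrak g$. So, after renumbering, $\omega_2=g^{-1}\omega_1g$ with $g\in\mathrm{SL}_2(C)$. The matrix $G=Y_2(Y_1g)^{-1}$ then satisfies
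$$dG=A(x_2)G\,dx_2-GA(x_1)\,dx_1.$$
In particular $G$ is algebraic over $C(x_1,x_2)$. If $x_1,x_2$ were independent, a column of $G$ would contradict Liouville's theorem in the variable $x_2$, over the constant field $\overline{C(x_1)}$. So $n=2$, and $G$ has entries in the algebraic closure $k$ of $C(x_1)$ in $F$.

*Step 3: conclusion.* Since $Y_2=GY_1g$, every element of $E$ is algebraic over $k(Y_1,\theta_1)$. So $\operatorname{td}E\le5$. Also $\dim\mathfrak h\ge r+3$, because $[\mathfrak h,\mathfrak h]$ has dimension at least three and maps to zero in $C^r$. By (6), $r=1$ and $\operatorname{td}E=5$.

Thus $Y_1$ is a generic point of $\mathrm{SL}_2$ over $k$, and $\theta_1$ is transcendental over $k(Y_1)$. This field contains $\tau_1$ and $\tau_2$. By (4), $\tau_1$ and $\tau_2$ are algebraically dependent over $C$.

Now $\tau_1$ is the ratio of the entries of $(1,0)Y_1$, and $\tau_2$ is a constant Möbius transform of the ratio of the entries of $(G_{11},G_{12})Y_1$. If $G_{12}\ne0$, these ratios are independent over $k$, since $\mathrm{SL}_2$ is doubly transitive on $\mathbb P^1$. Hence $G_{12}=0$, and $\tau_2$ is a constant Möbius transform of $\tau_1$.

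Since $\{\tau_j,x_j\}=2q(x_j)$, the chain rule gives (3) for $(x,y)=(x_1,x_2)$. Lemma 6 gives $x_2=\pm x_1$, a contradiction. ∎

## 4. Proof of Theorem 1

We return to the fixed number $\mu=\kappa^2-\frac14$. Call $S\subset\mathcal Z^n$ *scattered* if each point of $S$ has pairwise distinct coordinates and each coordinate projection is injective on $S$.

**Proposition 7.** *There is $c=c(\kappa,n,d)$ with the following property. If $T,K\ge2$ and a nonzero polynomial $P$ of degree at most $d$ vanishes on a scattered set $S\subset[T,T^K]^n$, then $|S|\le K^c$.*

*Proposition 7 implies Theorem 1.* Induct on $n$, starting from the trivial case $n=0$. If $V$ is the whole torus there is nothing to prove. Otherwise let $P\ne0$ be one of its equations.

For each sign vector $\epsilon$, choose a maximal scattered set of zeros of $P(\epsilon_1x_1,\dots,\epsilon_nx_n)$ in $[T,T^K]^n$. By maximality, the special points in question lie on at most $n^2+2^nnK^c$ special hyperplanes $x_j=\pm x_k$ or $x_j=\beta$. Forgetting $x_j$ identifies each such hyperplane with $(\mathbb C^\times)^{n-1}$, where the induction hypothesis applies. ∎

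The proof of Proposition 7 occupies §§4.1–4.4.

### 4.1. Setup

Suppose the proposition is false. We may assume $K$ is an integer. For each $\nu$ there are then $T_\nu,K_\nu,P_\nu,S_\nu$ with $|S_\nu|>K_\nu^{2\nu}$. We usually omit the index $\nu$, and we ignore finitely many $\nu$ when convenient.

Discard the $O(K^\nu)$ points having a coordinate below $K^\nu$, and replace $T$ by $\max(T,K^\nu)$. We then have
$$T\ge K^\nu,\qquad|S|\ge K^\nu.\tag{7}$$
Normalise $P=\sum p_\alpha x^\alpha$ so that $\max|p_\alpha|=|p_{\alpha_0}|=1$.

Let $\mathcal S=\bigsqcup_\nu S_\nu$. Call $E\subset\mathcal S$ *thin* if there is $c$ with $|E\cap S_\nu|\le K_\nu^c$ for all $\nu$. The thin sets form a proper ideal. Fix an ultrafilter on $\mathcal S$ containing no thin set, and let "almost everywhere" (a.e.) refer to it. Note that $\nu\to\infty$ along the ultrafilter.

We use the following terms, in which $c$ is always independent of $\nu$.

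* A function of $\nu$ is *small* if it is at most $K^c$ for some $c$.
* A function $f:\mathcal S\to\mathbb C$ is *moderate* if $|f|\le T^{K^c}$ a.e. for some $c$.
* It is *negligible* if, for every $c$, $|f|\le T^{-K^c}$ a.e.

A function that is not negligible has a moderate reciprocal. By (7), $\exp(-T^{1/4})$ is negligible.

For $x\in\mathcal S$ put $t_j=\theta(x_j)/\pi\in\mathbb Z$, $a_j=a(x_j)$ and $b_j=b(x_j)$. Consider the moderate map
$$z=\big((x_j,t_j,a_j,b_j)_{j\le n},\ \mu,\ \pi,\ (p_\alpha)\big):\mathcal S\to\mathbb C^N.$$
Let $Z=\big((\mathsf x_j,\mathsf t_j,\mathsf a_j,\mathsf b_j)_j,\mathsf m,\varpi,(\mathsf p_\alpha)\big)$ be the corresponding indeterminates. Their number $N$ is fixed.

A sequence $R=(R_\nu)$ of integer polynomials is *admissible* if, for some $c$, its degrees are at most $K^c$ and its coefficients have absolute value at most $T^{K^c}$. It is *nonzero* if every $R_\nu$ is nonzero. Sums, products and derivatives of admissible polynomials are admissible. So are divisors in $\mathbb Z[Z]$ of a nonzero admissible polynomial, by Gelfond's inequality. So are determinants of small size with uniformly admissible entries.

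An admissible $R$ is a *relation* if $R(z)$ is negligible. A set $I$ of indeterminates is *free* if no nonzero relation involves only the indeterminates in $I$.

Each $\{\mathsf t_j\}$ is free. Indeed, $t_j$ is injective on each $S_\nu$, so a nonzero admissible polynomial in $\mathsf t_j$ takes nonzero integer values outside a thin set.

Finally, by (1), the operator $\pi x_j^2\,d/dx_j$ is represented by the vector field with integer coefficients
$$\xi_j=\mathsf x_j^2\mathsf b_j\partial_{\mathsf t_j}+\varpi\Big(\mathsf x_j^2\partial_{\mathsf x_j}-2\mathsf x_j^2\mathsf a_j\mathsf b_j\partial_{\mathsf b_j}+\big(\mathsf x_j^2(\mathsf b_j^2-\mathsf a_j^2-1)+\mathsf m\big)\partial_{\mathsf a_j}\Big).$$

### 4.2. The auxiliary polynomial

**Lemma 8.** *Let $J$ be a free set consisting of $e\ge1$ of the $\mathsf t_j$. For any finite list of relations $Q_l$, every minor of order $n-e+1$ of the matrix $(\xi_jQ_l)$ is a relation.*

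*Proof.* Put $p=n-e+1$. Suppose that a minor formed from $Q_1,\dots,Q_p$ is not a relation.

Let $\Omega=\{w\in\mathbb C^n:|w_j|>T^{1/2}\text{ for all }j\}$. Define $\tilde z(w)$ on $\Omega$ like $z$, with $x$ replaced by $w$ and with $\theta,a,b$ replaced by the functions of Lemma 4. Put
$$G=(Q_1(\tilde z),\dots,Q_p(\tilde z)),\qquad f=(\tilde t_J,G).$$
Thus $f$ consists of $n+1$ holomorphic functions of $n$ variables.

By Lemma 4, both $f(x)-(t_J,0)$ and $\pi x_j^2\,\partial_jG_l(x)-(\xi_jQ_l)(z)$ are negligible. There is therefore a small positive integer $A$ such that:

1. $|f_i(w)|\le|w_1\cdots w_n|^A$ on $\Omega$, for all $i$;
2. for almost every $x$, the map $dG(x):\mathbb C^n\to\mathbb C^p$ has a right inverse of norm at most $T^A$ in the sup norms.

Let $c_n$ be a large integer depending only on $n$. Define the small integers
$$\lambda=c_nAK,\qquad D=4\lambda^{n+1},\qquad B=\lambda^{n+2}=\tfrac14c_nAKD.$$

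*Construction.* For $\gamma\in\{0,\dots,D-1\}^{n+1}$, the function $f^\gamma/(w_1\cdots w_n)^{(n+1)AD}$ is bounded by $1$ on $\Omega$. It is therefore a power series in the variables $T^{1/2}/w_j$, with coefficients of modulus at most $1$.

There are more than $T^{D^{n+2}}$ ways to form a linear combination of these functions with integer coefficients in $[0,T^D]$. For each one, record the $B^n$ series coefficients whose exponents are all less than $B$. These have modulus at most $D^{n+1}T^D\le T^B/3$.

Divide the ranges of their real and imaginary parts into intervals of length $T^{-B}$. This gives at most $T^{4B^{n+1}}<T^{D^{n+2}}$ boxes, so two combinations fall in the same box. Their difference corresponds to a nonzero integer polynomial $\Phi$, with partial degrees less than $D$ and coefficients bounded by $T^D$. Its recorded series coefficients have modulus at most $2T^{-B}$.

Hence, for $T/2\le|w_j|\le2T^K$,
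$$|\Phi(f(w))|\le(2T^K)^{n(n+1)AD}\Big(2B^nT^{-B}+n2^nD^{n+1}T^D(2T^{-1/2})^B\Big)\le T^{-B/3},$$
provided $c_n$ and $\nu$ are large. The polynomial $\Phi$ depends only on $\nu$ and is admissible.

*Extraction of a relation.* Write $\Phi(U,W)=\sum_\beta\Phi_\beta(U)W^\beta$, with $U\in\mathbb C^e$ and $W\in\mathbb C^p$. Let $\sigma\le nD$ be the least $|\beta|$ with $\Phi_\beta\ne0$.

For $x\in\mathcal S$, put $f^x=f-f(x)+(t_J,0)$. The shift is negligible, and the derivatives of $\Phi$ are moderate on the relevant range. So, for almost every $x$, we have $|\Phi(f^x)|\le2T^{-B/3}$ on the closed unit polydisc about $x$.

Given $u\in\mathbb C^p$ with all $|u_i|=1$, choose $v$ with $dG(x)v=u$ and $|v|\le T^A$. The coefficient of $\zeta^\sigma$ in $\Phi(f^x(x+\zeta v))$ is exactly
$$\sum_{|\beta|=\sigma}\Phi_\beta(t_J)u^\beta.$$
By Cauchy's estimate on $|\zeta|\le T^{-A}$, its modulus is at most $2T^{-B/3+nAD}<1$. Taking Fourier coefficients in $u$ gives $|\Phi_\beta(t_J)|<1$ for $|\beta|=\sigma$. These numbers are integers, so they vanish. A nonzero $\Phi_\beta$ with $|\beta|=\sigma$ now contradicts the freeness of $J$. ∎

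### 4.3. From approximate to exact relations

**Lemma 9.** *Let $I$ be free, let $R_1,\dots,R_s$ be relations, and let $R_0$ be admissible but not a relation. Then, for some $\nu$, there is $z^*\in\mathbb C^N$ whose coordinates in $I$ are algebraically independent over $\mathbb Q$, such that*
$$R_{1,\nu}(z^*)=\dots=R_{s,\nu}(z^*)=0,\qquad R_{0,\nu}(z^*)\ne0.$$

*Proof.* Suppose not. Introduce a variable $W$ and put $R_{s+1}=1-WR_0$. The field $\overline{\mathbb Q(I)}$ embeds in $\mathbb C$. So, for every $\nu$, the polynomials $R_1,\dots,R_{s+1}$ have no common zero over this field, as polynomials in $W$ and the variables outside $I$.

We use the effective Nullstellensatz [Ko]. If polynomials of degree at most $\Delta$, where $\Delta\ge3$, in at most $N+1$ variables over a field have no common zero over its algebraic closure, then they generate $1$ with multipliers of degree at most $\Delta^{N+1}$.

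Here this bound is small. The coefficients of the multipliers therefore solve a linear system over $\mathbb Q(I)$ of small size, whose entries are uniformly admissible elements of $\mathbb Z[I]$. Cramer's rule gives an identity
$$R=\sum_{i=1}^{s+1}B_iR_i$$
with $0\ne R_\nu\in\mathbb Z[I]$, and with $R$ and all $B_i$ admissible.

Substitute $Z=z$ and the moderate function $W=1/R_0(z)$. Then $R(z)$ is negligible, contrary to the freeness of $I$. ∎

### 4.4. End of the proof of Proposition 7

Choose a maximal free subset $J$ of $\{\mathsf t_1,\dots,\mathsf t_n\}$, and let $e=|J|\ge1$. Extend $J$ to a maximal free set $I$ of indeterminates. For each $Z_l\notin I$ choose a nonzero relation $Q_l\in\mathbb Z[I,Z_l]$. If $Z_l$ is one of the $\mathsf t_j$, choose $Q_l\in\mathbb Z[J,Z_l]$. We may arrange three further properties.

(i) *Each $Q_l$ is squarefree.* Replace $Q_l$ by the product $Q^\flat$ of its distinct nonconstant irreducible factors. A small power of $Q^\flat$ is an admissible multiple of the primitive part of $Q_l$. So $Q^\flat$ is a relation.

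(ii) *If $Z_l=\mathsf t_j$, no nonconstant factor of $Q_l$ involves only $\mathsf t_j$.* The product of such irreducible factors is not negligible at $z$, because $\{\mathsf t_j\}$ is free. So we may delete them.

(iii) *If $Z_l=\mathsf m$ and $\mu$ is generic, $Q_l$ has no factor $\mathsf m-\ell(\ell+1)$ with $\ell\ge0$ an integer.* The number of such factors is small, and their values at $\mu$ are bounded away from zero. So we may delete them.

Apply Lemma 9 to the following relations:

* all the $Q_l$, and all minors of order $n-e+1$ of $(\xi_jQ_l)$, which are relations by Lemma 8;
* the polynomial $\sum\mathsf p_\alpha\mathsf x^\alpha$;
* if $\mu=\ell(\ell+1)$, also $\mathsf m-\ell(\ell+1)$ and the numerators of $\mathsf b_j-b_\ell(\mathsf x_j)$ in lowest terms.

Take
$$R_0=\varpi\,\mathsf p_{\alpha_0}\prod_j\mathsf x_j\mathsf b_j\prod_{j<k}(\mathsf x_j^2-\mathsf x_k^2).$$
This is not a relation, since $b_j\to1$, $S$ is scattered and $\mathcal Z$ is uniformly separated.

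Fix the resulting $\nu$ and $z^*$. Mark the coordinates of $z^*$ with stars, and put $F=\mathbb Q(z^*)$.

If $\mu$ is elementary, then $\mu^*=\mu$. If $\mu$ is generic, then $\mu^*$ is nonzero and generic, either by (iii) or because $\mathsf m\in I$.

Each $t_j^*$ is algebraic over $\mathbb Q(t_J^*)$. It is also transcendental over $\mathbb Q$. This is clear for $\mathsf t_j\in J$. For $\mathsf t_j\notin J$, the minimal polynomial of an algebraic $t_j^*$ would divide the corresponding $Q_l$, contrary to (ii).

By (i), $\partial Q_l/\partial Z_l$ is nonzero at $z^*$. Hence a vector $v\in F^N$ equals $\partial z^*$ for a derivation $\partial$ of $F$ exactly when $dQ_l(z^*)v=0$ for all $l$.

The matrix $(\xi_jQ_l)(z^*)$ has rank at most $n-e$. So there is a space of dimension at least $e$ of vectors $\lambda\in F^n$ for which $F$ has a derivation with
$$\partial z^*=\sum_j\lambda_j\xi_j(z^*).\tag{8}$$
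For such a derivation, $\partial t_j^*=\lambda_j(x_j^*)^2b_j^*$. If $\partial t_J^*=0$, then all $\partial t_j^*$ vanish, so $\lambda=0$. The linear map $\lambda\mapsto\partial t_J^*\in F^e$ is therefore injective, and hence bijective.

For $v\in\mathbb Q^e$, let $\partial_v$ be the derivation (8) with $\partial_vt_J^*=v$. Since $t_j^*$ is algebraic over $\mathbb Q(t_J^*)$ and transcendental over $\mathbb Q$, the $\mathbb Q$-linear map $v\mapsto\partial_vt_j^*$ is nonzero. Choose $v$ outside the $n$ kernels. Put $\partial=\partial_v$ and $C=\ker\partial$.

Then every $\lambda_j$ is nonzero, so $\partial x_j^*\ne0$. The field $C$ contains $\mu^*$, $\pi^*$ and all $p_\alpha^*$. It also contains $e-1$ independent rational linear forms in $t_J^*$. Hence $\operatorname{td}_CC(t_1^*,\dots,t_n^*)=1$.

By (8), the tuples $(x_j^*,\pi^*t_j^*,a_j^*,b_j^*)$ are phases for the parameter $\mu^*$. We have $x_j^*\ne\pm x_k^*$ for $j\ne k$. But $\sum p_\alpha^*(x^*)^\alpha=0$ is a nontrivial equation over $C$. This contradicts Proposition 5(b), and proves Proposition 7 and Theorem 1. ∎

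### 4.5. Proof of Corollary 2

(a) We may assume $H$ is large. Let $M=2|\mathcal Z\cap[0,H]|\asymp H$. Apply Theorem 1 with $T=2$ and $K=\log_2H$, so that $K^c<M$.

A $k$-dimensional maximal special subvariety $W\subset V$ of height at most $H$ has $M^k$ special points of height at most $H$. A special subvariety not containing $W$ contains at most $M^{k-1}$ of them. So some member of the covering contains $W$, and equals $W$ by maximality.

(b) For the points of height in $[U,U^2]$, apply Theorem 1 with $T=\max(2,U^\delta)$ and $K=2/\delta$. Each point being counted must itself be a member of the covering, so there are $O(1)$ of them. The range $[2,H]$ is covered by $O(\log\log H)$ such intervals.

(c) We may drop the constant coordinates. Each remaining coordinate takes each value finitely often on $V$. So, apart from finitely many special points, all coordinates are large. Any two of them are algebraic functions of each other, which gives $\log|x_j|\asymp_V\log|x_k|$. Now apply (b). ∎

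## 5. Proof of Theorem 3

We induct on $m$, the case $m=0$ being trivial. Let $N'=N(\kappa,m-1)$. For distinct $Q,Q'\in\mathbb R^m$ and numbers $\beta,\beta'$, each of the two conditions
$$|P-Q|=|P-Q'|,\qquad(|P-Q|,|P-Q'|)=(\beta,\beta')\tag{9}$$
confines $P$ to a hyperplane. Each therefore holds for at most $N'$ points of a Bessel distance set.

Theorem 1 will force a large Bessel distance set to contain points at widely separated scales. We then rule out that configuration by a different argument.

### 5.1. Separation of scales

**Lemma 10.** *There is $c=c(\kappa,m)$ with the following property. Let $\Lambda\subset\mathbb R^m$ be a Bessel distance set, and let $L\ge2$, $R\ge2L$, $K\ge1$. If $\Lambda$ has $m+2$ points with $R\le|Q|\le R^K$, then it has at most $N'(3K)^c$ points with $|P|\le L$.*

*Proof.* Call the outer points $Q_1,\dots,Q_{m+2}$. For $P\in\Lambda$ with $|P|\le L$, the tuple $(|P-Q_j|)_j$ is a special point. Its coordinates lie in $[T,T^{3K}]$, where $T=R/2$.

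By a dimension count, any $m+1$ quadratic polynomials in $m$ variables satisfy a nonzero polynomial equation of degree bounded in terms of $m$. Apply this to each choice of $m+1$ of the polynomials $|P-Q_j|^2$. Our special points then lie on a variety $V$ of dimension at most $m$, defined in bounded degree.

A special subvariety of $V$ has codimension at least two in $(\mathbb C^\times)^{m+2}$. So it has two constant coordinates or satisfies an equation $x_j=\pm x_k$. By (9), it accounts for at most $N'$ points $P$. Now apply Theorem 1. ∎

Suppose that there are arbitrarily large finite Bessel distance sets in $\mathbb R^m$. Given $\nu\ge2$, choose an integer $k>\max(\nu,N'(3\nu)^c)$, and a finite Bessel distance set $\Lambda$ that is very large in terms of $k$.

Let $L$ be the least radius of a closed ball centred in $\Lambda$ that contains at least $k$ points of $\Lambda$. Then $L>2$. Translate the centre to $0\in\Lambda$, and put
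$$A_\nu=\{P\in\Lambda:|P|\le L\}.$$
The ball of radius $2L$ is covered by $O_m(1)$ sets of diameter less than $L$. By minimality of $L$, it contains $O_m(k)$ points of $\Lambda$.

List the remaining points by increasing norm, and take every $(m+2)$th one. By Lemma 10 and the choice of $k$, we obtain $Q_1,\dots,Q_{2m+2}\in\Lambda$ with
$$|Q_1|>(2L)^\nu,\qquad|Q_{j+1}|>|Q_j|^\nu.$$
All these data depend on $\nu$.

Fix an ultrafilter on $\bigsqcup A_\nu$ containing no set that meets the $A_\nu$ in boundedly many points. From now on "a.e." refers to this ultrafilter.

By (9), at most one of the functions $P\mapsto|P-Q_j|$ agrees a.e. with a function of $\nu$ alone. Discard one $Q_j$ so that none of the remaining functions does, and renumber. Put $M=2m+1$, $R_0=L$ and $R_j=|Q_j|$. Then
$$R_j\ge R_{j-1}^{\nu}\qquad(1\le j\le M).\tag{10}$$

Define functions of $P\in\bigsqcup A_\nu$ by
$$y_j=|P-Q_j|-R_j,\qquad\phi_j=\theta(R_j+y_j)-\theta(R_j).$$
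We have $|y_j|\le L$ and $\phi_j=O(L)$. Since $0,P,Q_j\in\Lambda$, we also have $\phi_j\in\pi\mathbb Z$.

### 5.2. One field for each scale

For $0\le j\le M$, consider the ring of complex functions $f$ with $|f|\le R_j^c$ a.e. for some $c$. Let $F_j$ be its quotient by the ideal of those $f$ such that, for every $c$, $|f|\le R_j^{-c}$ a.e. This is a field.

Let $k_j\subset F_j$ be the subfield represented by functions of $\nu$ alone. It contains $\mathbb C$. It is algebraically closed, because the roots of a monic polynomial with coefficients $O(R_j^c)$ are $O(R_j^c)$.

Let $g$ be the list consisting of the $m$ coordinates of $P$ and of $y_1,\dots,y_M$. It defines a list in every $F_j$. Put
$$r_j=\operatorname{td}_{k_j}k_j(g).$$

Write $\|\Psi\|$ for the largest modulus of a coefficient of a polynomial $\Psi$. Normalising this norm to one gives the following criterion. A sublist $g'$ is algebraically independent over $k_j$ exactly when, for every sequence $\Psi=(\Psi_\nu)$ of complex polynomials of bounded degree, there is $c$ with
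$$\|\Psi\|\le R_j^c\,|\Psi(g')|\quad\text{a.e.}\tag{11}$$

Independence at scale $j-1$ therefore implies independence at scale $j$. Moreover $r_M\le m$, since $(y_j+R_j)^2=|P-Q_j|^2$ is an equation over $k_M$. Thus
$$0\le r_0\le r_1\le\dots\le r_M\le m.$$
Call $j\ge1$ *stable* if $r_{j-1}=r_j$. There are at least $m+1$ stable indices. The next two lemmas therefore give the desired contradiction.

**Lemma 11.** *Among any $m+1$ indices in $\{1,\dots,M\}$ there is a $j$ such that $\phi_j\in k_j(g)$ in $F_j$.*

*Proof.* By (2),
$$\phi_l=-\langle P,Q_l/R_l\rangle+O(L^2/R_l).\tag{12}$$
Consider the integer vectors $(\phi_l(P)/\pi)_l\in\mathbb Z^{m+1}$, where $l$ runs over the given indices and $P\in A_\nu$. The main terms in (12) are linear in $P\in\mathbb R^m$. So the determinant of any $m+1$ of these vectors is $O(L^{m+2}/R_1)$. By (10), it is zero for large $\nu$.

By Cramer's rule there are integers $c_l=O(L^m)$, depending on $\nu$ and not all zero, with $\sum c_l\phi_l=0$ on $A_\nu$. The least index $j$ with $c_j\ne0$ is the same almost everywhere.

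The element $c_j$ is invertible in $k_j$. For $l>j$, the error in (12) is zero in $F_j$, by (10). So in $F_j$, $\phi_j$ is a $k_j$-linear combination of the coordinates of $P$. ∎

**Lemma 12.** *If $j$ is stable, then $\phi_j\notin k_j(g)$ in $F_j$.*

*Proof.* First, $y_j$ is transcendental over $k_{j-1}$. Otherwise it would lie in $k_{j-1}$, and so it would be within $o(1)$ of a function of $\nu$. As $\mathcal Z$ is uniformly separated, $|P-Q_j|$ would then agree a.e. with a function of $\nu$. We excluded this.

Extend $y_j$ to a sublist $(y_j,g')$ of $g$ that is a transcendence basis at scale $j-1$. By stability it is also one at scale $j$.

Suppose that $\phi_j\in k_j(g)$. Then there is a sequence $\Phi$ of polynomials of bounded degree, with $\|\Phi\|=1$, such that $\Phi(y_j,g',\phi_j)=0$ in $F_j$.

For a fixed integer $s\ge1$ put
$$\Theta_s(Y)=\sum_{i=1}^s\frac{\theta^{(i)}(R_j)}{i!}Y^i,\qquad\Psi_s(Y,G)=\Phi(Y,G,\Theta_s(Y)).$$
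By (2), $\phi_j-\Theta_s(y_j)=O_s(L^{s+1}R_j^{-s-2})$. Since $L=R_j^{o(1)}$, it follows that $|\Psi_s(y_j,g')|\le R_j^{-s-1}$ a.e.

Now apply (11) at the *lower* scale $j-1$. Together with (10), it gives
$$\|\Psi_s\|\le R_{j-1}^{c(s)}R_j^{-s-1}\le R_j^{-s}\quad\text{a.e.}$$
The coefficient of a fixed monomial in $\Psi_s$ does not depend on $s$ once $s$ is large. That coefficient is therefore zero in $k_j$.

Let $\Theta\in k_j[[Y]]$ be the full series $\sum_{i\ge1}\theta^{(i)}(R_j)Y^i/i!$. We have shown that $\Phi(Y,G,\Theta(Y))=0$ over $k_j$. The polynomial $\Phi$ is nonzero over $k_j$. Taking the coefficient of a suitable monomial in $G$ shows that $\Theta$ is algebraic over $k_j(Y)$.

On the other hand, by (1) and (2), each Taylor coefficient of $a$ and $b$ at $R_j$ is bounded as $\nu$ varies. Their Taylor series thus define elements $\hat a,\hat b\in k_j[[Y]]$, and $\hat b\ne0$ because $b(R_j)\to1$. The identities (1), and $b=b_\ell$ in the elementary case, hold coefficient by coefficient.

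So $(R_j+Y,\Theta,\hat a,\hat b)$ is a phase in the differential field $\big(k_j((Y)),d/dY\big)$. The algebraicity of $\Theta$ contradicts Proposition 5(a). ∎

Lemma 11, applied to $m+1$ stable indices, contradicts Lemma 12. This completes the induction and proves Theorem 3. ∎
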